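\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainL}{Main Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\CD}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\HF}{\widehat{F}}
\newcommand{\MF}{\mathcal{F}}
\newcommand{\MS}{\mathcal{S}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{mod}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\id}{\mathrm{id}}

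\begin{document}

\title[Entire functions with bounded type Siegel disks]{A topological characterization of transcendental entire functions with bounded type Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Since the work of Douady and Ghys, bounded type Siegel disks have been studied by surgery on models. For rational maps, Zhang determined which models can be realized. For transcendental entire functions the models have been built one family at a time, most recently by Yang, Zhang and Zhang for $e^{1-\lambda}ze^z$.

In this paper we solve the realization problem for entire maps with finitely many singular values and one invariant Siegel disk of bounded type. Suppose that such a topological map rotates the closed unit disk, has a critical point on the unit circle, and that each of its singular orbits is finite or enters the closed disk. We prove that it is equivalent to an entire function if and only if it has no Levy cycle. The function is then unique up to affine conjugacy, and its Siegel disk is a quasi-disk. Nothing is assumed about the order of growth, the number of critical points or the number of asymptotic tracts.
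\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Let $f$ be a holomorphic map with a fixed point of multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational. The largest domain around this point on which $f$ is conjugate to a rotation, if there is one, is a \emph{Siegel disk}. It exists when $\theta$ is of \emph{bounded type}, that is, when the partial quotients of $\theta$ are bounded. Much of what is known about its boundary goes back to a construction of Douady and Ghys \cite{Dou87}: one builds a model in which the rotation disk is visible, and straightens it by quasiconformal surgery. With such models Zhang proved that all bounded type Siegel disks of rational maps are quasi-disks \cite{Zha11}. He also extended Thurston's theorem \cite{DH93} so as to decide which topological models come from rational maps.

\begin{thm}[\cite{Zha08}]\label{thm:Zhang}
Let $F$ be a branched covering of the sphere of finite degree which is a rotation of bounded type on the closed unit disk, has a critical point on the unit circle, and has only finitely many postcritical points outside the closed disk. Then $F$ is realized by a rational map with a Siegel disk if and only if it has no Thurston obstruction outside the disk.
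\end{thm}

The proof uses the compactness of families of Blaschke products of fixed degree, which has no counterpart in infinite degree. For transcendental entire functions, models are known only for particular families. Geyer treated $\lambda ze^z$ \cite{Gey01} and Zhang treated $\lambda\sin z$ \cite{Zha05}. Zakeri treated the functions $Pe^Q$, with $P$ and $Q$ polynomials, when the disk is centered at $0$ \cite{Zak10}. Ch\'eritat and Epstein treated certain maps with few singular values, one of which is the center of the disk \cite{Che06,CE18}.

Recently Yang, Zhang and Zhang proved that the bounded type Siegel disk of $e^{1-\lambda}ze^z$ centered at $\lambda-1$ is a quasi-disk \cite{YZZ26}. Here a singular value lies \emph{outside} the disk, and the model must keep it fixed while producing the right rotation number. They reconcile the two conditions by a winding number argument in a plane of parameters, based on explicit estimates for $ze^z$. This leads to the general question: \emph{which transcendental models with a rotation disk are realized by entire functions?}

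For \emph{finite} postsingular sets, Thurston's theory has been extended to exponential maps by Hubbard, Schleicher and Shishikura \cite{HSS09}, and to further classes by Shemyakov \cite{She22} and Prochorov \cite{Pro24}. General postsingularly finite entire maps are the subject of a recent preprint of van Strien \cite{vS26}. In our question the postsingular set is dense in a curve, and the relevant Teichm\"uller space has infinite dimension.

\subsection{Main results}

Let $\theta$ be irrational and $R_\theta(z)=e^{2\pi i\theta}z$. A \emph{Siegel premodel} with rotation number $\theta$ is a pair $(F,A)$ of the following kind. The map $F$ is $g\circ\varphi$, where $\varphi:\C\to\C$ is quasiconformal and $g$ is a transcendental entire function whose set $S(F):=S(g)$ of singular values is finite. The set $A\subset\C\setminus\CD$ is finite, and
\begin{itemize}
\item $F=R_\theta$ on $\CD$, and $F$ has a critical point on $\T=\partial\D$;
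\item $S(F)\cup F(A)\subset A\cup\CD$.
\end{itemize}
Thus critical and asymptotic values may have finite orbits, or may lie or land anywhere in $\CD$.

An entire function $f$ \emph{realizes} $(F,A)$ if $\phi_0\circ F=f\circ\phi_1$ for two quasiconformal maps $\phi_0,\phi_1:\C\to\C$ which are conformal in $\D$ and isotopic relative to $A\cup\CD$. Then $\phi_0(\D)$ is a Siegel disk of $f$, bounded by a quasi-circle through a critical point.

A \emph{Levy cycle} of $(F,A)$ is a cyclically ordered finite family of disjoint Jordan curves $\gamma_j\subset\C\setminus(A\cup\CD)$ with two properties. Each $\gamma_j$ surrounds at least two points of $A$ and does not surround $\D$. Each $\gamma_{j+1}$ is isotopic in $\C\setminus(A\cup\CD)$ to a component of $F^{-1}(\gamma_j)$ on which $F$ is injective.

\begin{thmx}\label{thm:A}
A Siegel premodel with a bounded type rotation number is realized by an entire function if and only if it has no Levy cycle. The entire function is unique up to affine conjugacy.
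\end{thmx}

Conversely, let $f$ be a transcendental entire function with finitely many singular values and an invariant bounded type Siegel quasi-disk $\Delta$. If $\partial\Delta$ contains a critical point and the postsingular set is finite outside $\overline\Delta$, then $f$ is quasiconformally conjugate to a premodel that it realizes. So Theorem \ref{thm:A} classifies all these functions. The condition on Levy cycles is often automatic.

\begin{thmx}\label{thm:B}
Let $\theta$ be of bounded type.
\begin{enumerate}
\item[(a)] A Siegel premodel $(F,A)$ with rotation number $\theta$ is realized if at most one point of $A$ belongs to a cycle without critical points.
\item[(b)] Let $g$ be any transcendental entire function with finitely many singular values and a critical point $c$. Let $s_1,\dots,s_r$ be the singular values other than $g(c)$. Choose integers $k_j\geq1$ and points $w_j\in\CD\setminus\{1\}$. Then there are quasiconformal maps $\chi_0,\chi_1$ such that $f=\chi_0\circ g\circ\chi_1^{-1}$ is entire and has a Siegel quasi-disk $\Delta$ with rotation number $\theta$ and $\chi_1(c)\in\partial\Delta$. In the linearizing coordinate $\overline\Delta\to\CD$ that sends $\chi_0(g(c))$ to $1$, the orbit of $\chi_0(s_j)$ first enters $\overline\Delta$ at time $k_j$ and at the point $w_j$.
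\end{enumerate}
\end{thmx}

The quasi-disk theorem of \cite{YZZ26} is a case of (a) with $\#A=1$, and Geyer's theorem is a case with $A=\emptyset$. Part (a) also gives bounded Siegel quasi-disks with an asymptotic value at a prescribed point of the boundary; see \S\ref{subsec:B}. We do not treat meromorphic functions or maps with several periodic Siegel disks.

\subsection{Idea of the proof}

Following Zhang \cite{Zha08}, we reflect $F$ in the unit circle and approximate $\theta$ by rational numbers. This gives postsingularly finite maps of $\C\setminus\{0\}$. We realize them by holomorphic maps $G_n$. The main task is to prove that the $G_n$ converge, and there are two steps.

First, the geometry near the circle stays bounded. If it did not, long arcs of the circle would face each other across thin cylinders. On such a cylinder an iterate of $G_n$ is either close to an isometry or expands by a definite factor, whatever the growth of $G_n$ may be. Since $G_n$ is a homeomorphism of the circle, it is close to an isometry almost everywhere. It must then commute with a reflection of the circle, which an irrational rotation cannot do. The idea of spreading a degeneration around the circle comes from Herman and \'Swi\k{a}tek, and from Dudko and Lyubich \cite{DL22}.

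Second, the marking of the points away from the circle stays bounded. Otherwise we graft the circle dynamics of one fixed $G_m$ into all the $G_n$. This gives a divergent sequence of \emph{almost} fixed points of a single Thurston pullback map. We show that such a sequence produces a Levy cycle or an almost obstructing multicurve, and that neither exists. Here we follow the sequence along a limiting Teichm\"uller ray, in the spirit of Karlsson's Wolff--Denjoy arguments \cite{Kar14}; for related uses of foliations see \cite{Wal19,KP26}. The same statement realizes the postsingularly finite approximations. That case is only a tool here. We include its proof because we need two essential singularities and an error term.

\medskip
\noindent\textbf{Organization of the paper.}
In \S\ref{sec:main} we state the Main Lemma and deduce Theorems \ref{thm:A} and \ref{thm:B} from it. In \S\ref{sec:escape} we study divergent sequences in Teichm\"uller space. The Main Lemma is proved in \S\ref{sec:model}.

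\medskip
\noindent\textbf{Notations.}
We write $\C^*=\C\setminus\{0\}$ and $\iota(z)=1/\bar z$. For a Jordan curve $\gamma\subset\C$, the bounded complementary component is $\gamma^{\Int}$. The Euclidean length of an arc $I$ is $|I|$. We identify $\T$ with $\R/\Z$ when convenient. The same letter then denotes a circle homeomorphism and its chosen lift, or a subset of $\T$ and its preimage in $\R$. A \emph{collar} is an annulus $\{1/R<|z|<R\}$.

\section{Proofs of the main results}\label{sec:main}

\subsection{Some basic properties}

Fix a premodel $(F,A)$ with irrational rotation number $\theta$. The maximum principle gives the following fact, for $F$ and for any other quasiregular map $\C\to\C$ with finitely many singular values.

\begin{lem}\label{lem:max}
Let $\delta$ be a Jordan curve avoiding the singular values of $F^k$, and let $\gamma$ be a closed component of $F^{-k}(\delta)$. Then $\gamma^{\Int}$ is a component of $F^{-k}(\delta^{\Int})$, mapped properly onto $\delta^{\Int}$. In particular, distinct closed components have disjoint interiors.
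\end{lem}

Along a cycle of curves that lift with degree one, the interiors are therefore mapped homeomorphically. The marked points in them are mapped injectively, hence are permuted. So the points of $A$ surrounded by a Levy cycle are periodic, and their cycles contain no critical point.

We will use two classical theorems on circle maps.

\begin{thm}[\cite{Yoc84,Swi98,Pet00}]\label{thm:circle}
Let $G$ be a real-analytic orientation-preserving homeomorphism of $\T$ with irrational rotation number $\theta$. Then $G$ is conjugate to $R_\theta$ (Yoccoz). If $\theta$ is of bounded type, the conjugacy is quasisymmetric (Herman--\'Swi\k{a}tek).
\end{thm}

We also use two standard facts on isotopies. An isotopy that fixes the singular values of a map lifts under that map; see \cite[\S2.2]{Pro24}. Homotopies of curves, arcs and homeomorphisms on a surface of finite type can be replaced by isotopies \cite{Eps66}.

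\subsection{Construction of the symmetric models}\label{subsec:models}

Put $Y=(S(F)\cup F(A))\cap\D$. Choose $y_0\in\T\setminus S(F)$ and a set $A_1\subset F^{-1}(y_0)\setminus(A\cup\CD)$ with $\#A_1=\#Y$. Let $\omega$ be a quasiconformal map which is the identity outside a compact subset of $\D$ and satisfies $\omega(Y)=\iota(A_1)$. Define $\HF:\C^*\to\EC$ by
\[
\HF=\omega\circ F\ \text{ on }\{|z|\geq1\},\qquad \HF\circ\iota=\iota\circ\HF,
\]
and put
\[
B=A\cup A_1\cup\iota(A\cup A_1)\cup\{0,\infty\},\qquad V=(S(F)\cup F(A)\cup\{y_0\})\cap\T.
\]
The map $\HF$ is quasiregular and equals $R_\theta$ on $\T$. It is a covering over $\EC\setminus(B\cup V)$, and $\HF(B\cap\C^*)\subset B\cup V$. A critical point of $F$ on $\T$ of local degree $d$ has local degree $2d-1$ for $\HF$. Fix the image $v_0\in V$ of one such point, and let $d_*$ be the largest local degree of $\HF$ on $\T$.

Let $\MS$ be the group of orientation-preserving homeomorphisms of $\EC$ that commute with $\iota$ and fix $0$ and $\infty$. A \emph{model} is a map
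\[
G=\phi\circ\HF\circ(\phi')^{-1},
\]
given together with quasiconformal maps $\phi,\phi'\in\MS$ and an isotopy in $\MS$ from $\phi$ to $\phi'$ that is constant on $B$. Put $B_G=\phi(B)$ and $V_G=\phi(V)$. A lift of $\phi|_\T$ to $\R$ determines, through the isotopy, a lift of $\phi'|_\T$. With the lift $x\mapsto x+\theta$ of $\HF$, this determines a lift of $G|_\T$.

Let $\vartheta\in\R$, and let $\alpha:V\to\R$ be strictly increasing and commute with $x\mapsto x+1$. Let $O$ be the closure of $\alpha(V)+\vartheta\Z$. We say that $G$ has \emph{data} $(\vartheta,\alpha)$ if there is a lift $h$ of an orientation-preserving circle homeomorphism such that
\[
h\circ\alpha=\phi\ \text{ on }V,\qquad G(h(x))=h(x+\vartheta)\ \text{ for }x\in O.
\]
For instance, $\HF$ itself is a model with data $(\theta,\id)$.

\begin{lem}\label{lem:equiv}
Let $G_1,G_2$ be models with the same data, with associated maps $\phi_j,h_j$. Then $\chi\circ G_1=G_2\circ\chi'$ for some $\chi,\chi'\in\MS$ that are isotopic in $\MS$ relative to $B_{G_1}\cup h_1(O)$. Moreover $\chi=h_2\circ h_1^{-1}$ on $\T$, and $\chi$ is isotopic to $\phi_2\circ\phi_1^{-1}$ relative to $B_{G_1}\cup V_{G_1}$. If $h_2\circ h_1^{-1}$ is quasisymmetric, then $\chi$ and $\chi'$ can be chosen quasiconformal.
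\end{lem}

\begin{proof}
A lift $u$ of a circle homeomorphism extends to a map $E(u)\in\MS$ supported in a thin collar, by linear interpolation between $u$ and the identity in logarithmic coordinates. The lifts $\phi_2\circ\phi_1^{-1}$ and $h_2\circ h_1^{-1}$ agree on $V_{G_1}$. Joining them by a straight segment and using $E$, we get an isotopy relative to $B_{G_1}\cup V_{G_1}$ from $\phi_2\circ\phi_1^{-1}$ to a map $\chi$ with the stated boundary values. In the quasisymmetric case, a further isotopy in the collar, relative to $\T$, makes $\chi$ quasiconformal.

Lifting, we get an isotopy relative to $B_{G_1}$ from $\phi_2'\circ(\phi_1')^{-1}$ to a map $\chi'$ with $\chi\circ G_1=G_2\circ\chi'$. Thus there is an isotopy $\chi_t$ in $\MS$ from $\chi$ to $\chi'$, relative to $B_{G_1}$, for whose end lifts this equation holds on $\R$. Since the data agree, the end lifts agree on $h_1(O)$. Let $u_t$ be the straight segment between them. Then $\chi_t\circ E(\chi_t^{-1}\circ u_t)$ is the required isotopy.
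\end{proof}

Let $G$ be a holomorphic model. A \emph{good disk} is a simply connected domain $D=\iota(D)$ that avoids $B_G$ and contains at most one point of $V_G$. By symmetry, $D\cap\T$ is an arc. The \emph{pullback} $D'$ of $D$ is the component of $G^{-1}(D)$ that contains $(G|_\T)^{-1}(D\cap\T)$.

\begin{lem}\label{lem:good}
The domain $D'$ is symmetric, simply connected and disjoint from $B_G$. The map $G:D'\to D$ is proper, has degree at most $d_*$, and has no critical point off $\T$. If $I\subset D\cap\T$ is a closed arc and $I'=(G|_\T)^{-1}(I)$, then
\[
\Mod(D'\setminus I')\geq\Mod(D\setminus I)/d_*.
\]
\end{lem}

\begin{proof}
If $D\cap V_G=\emptyset$, then $G:D'\to D$ is conformal. If $D\cap V_G=\{v\}$, then $D'$ contains $c=(G|_\T)^{-1}(v)$. So $D'\setminus\{c\}$ is a cyclic covering of $D\setminus\{v\}$, of degree $\deg_cG$. In both cases $D'$ avoids $B_G$, because $G(B_G\cap\C^*)\subset B_G\cup V_G$. The inequality follows by pulling back the extremal metric of $D\setminus I$.
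\end{proof}

The key statement is the following one, proved in \S\ref{sec:model}. It needs no arithmetic condition.

\begin{mainL}
Let $\theta$ be any irrational number. If $(F,A)$ has no Levy cycle, then there is a holomorphic model with data $(\theta,\id)$.
\end{mainL}

\subsection{Proof of Theorem \ref{thm:A}}

From now until the end of this section, $\theta$ is of bounded type.

\begin{proof}[Proof of the realization criterion]
Suppose that $f$ realizes $(F,A)$, and put
\[
W=\C\setminus\phi_0(A\cup\CD).
\]
Then $f:f^{-1}(W)\to W$ is a covering and $f^{-1}(W)\subsetneq W$. By the Schwarz lemma, a closed lift of degree one of a closed geodesic of $W$ is strictly shorter in $W$ than the geodesic. Hence there is no Levy cycle.

Conversely, suppose that there is no Levy cycle, and let $G$ be given by the Main Lemma. Its map $h$ is quasisymmetric by Theorem \ref{thm:circle}. Lemma \ref{lem:equiv} gives quasiconformal maps $\chi,\chi'$ with $\chi\circ\HF=G\circ\chi'$, isotopic relative to $B\cup\T$. Put $\psi_0=\chi\circ\omega$. Put $\psi_1=\psi_0$ on $\CD$ and $\psi_1=\chi'$ outside $\CD$. These two maps are quasiconformal and isotopic relative to $A\cup\CD$. The quasiregular map
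\[
\widetilde f=\psi_0\circ F\circ\psi_1^{-1}
\]
equals $G$ outside $\D$ and $\psi_0\circ R_\theta\circ\psi_0^{-1}$ in $\D$.

Give $\D$ the image under $\psi_0$ of the standard complex structure. Pull it back to the iterated preimages of $\D$ under $\widetilde f$, and keep the standard structure elsewhere. The result is invariant, and it has bounded dilatation because $G$ is holomorphic. Let $\Psi:\C\to\C$ integrate it. Then $f=\Psi\circ\widetilde f\circ\Psi^{-1}$ is entire and realizes $(F,A)$, with $\phi_j=\Psi\circ\psi_j$.
\end{proof}

We keep this $f$, and put $\Delta=\phi_0(\D)$ and $\mathcal B=\bigcup_{k\geq1}f^{-k}(\Delta)$. The next lemma is modeled on an argument of McMullen \cite{McM98}.

\begin{lem}\label{lem:bubbles}
There is $C>1$ such that every point of $W$ close enough to $\partial\Delta$ is within hyperbolic distance $C$ of the center of a hyperbolic disk of radius $1/C$ contained in $\mathcal B$.
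\end{lem}

\begin{proof}
The statement is quasiconformally invariant, so we may work with $\widetilde f$. Let $z$ be outside $\CD$ and close to $\T$. Let $I\subset\T$ be the closed arc of length $|z|-1$ centered at $z/|z|$. The iterates of $G|_\T$ are uniformly quasisymmetric, so all the arcs $G^j(I)$ are short. Let $k\geq0$ be the first time at which $J=G^k(I)$ contains a critical point $c$.

Let $D$ be the round disk orthogonal to $\T$ at the endpoints of $J$. Its first $k$ pullbacks are good disks without critical points. So $G^{-k}$ has a univalent branch $\tau$ on $D$ that maps $J$ to $I$. By quasisymmetry and Koebe's theorem, $|\tau'|\asymp|I|/|J|$ near the center of $D$. Let $z'$ be the point halfway from the center of $D$ to $\partial D$, in the outward direction. Then $\tau(z')$ is at bounded hyperbolic distance from $z$.

The set $G^{-1}(\D)\setminus\CD$ contains a sector with vertex $c$. Hence it contains a hyperbolic disk $D_1$ of definite radius at bounded distance from $z'$. The branch $\tau$ extends univalently from $z'$ to a large hyperbolic disk containing $D_1$, since $G^k$ is a covering over $\EC\setminus(B_G\cup\T)$. Its image, and the first $k$ iterates of this image, avoid $\T$ and so lie outside $\CD$. By Koebe's theorem, $\tau(D_1)$ contains the required disk.
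\end{proof}

\begin{proof}[Proof of uniqueness]
We first show that there is no sequence of holomorphic quadratic differentials $q_n$ on $W$ with
\begin{equation}\label{eq:sampling}
\int_W|q_n|=1\quad\text{and}\quad\int_{W\cap\mathcal B}|q_n|\to0.
\end{equation}
This is an inequality of Luecking's type \cite{Lue81}. Such a sequence tends to zero locally uniformly, since every limit vanishes on an open set. The poles at the punctures are at most simple, so the mass near the punctures also tends to zero. Thus the mass concentrates near $\partial\Delta$. For $z$ near $\partial\Delta$, let $D_z$ and $D_z^+$ be the hyperbolic disks about $z$ of radii $1$ and $C+2$; they are embedded. By Lemma \ref{lem:bubbles} and normal families, for each $\eta>0$ there is $C_\eta$ such that
\[
\int_{D_z}|q_n|\leq\eta\int_{D_z^+}|q_n|+C_\eta\int_{D_z^+\cap\mathcal B}|q_n|.
\]
Summing over a net of points $z$ gives $1\leq C'\eta+o(1)$, with $C'$ independent of $\eta$. This is a contradiction.

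Now let $f_2$ be another realization. Then $\chi_0\circ f=f_2\circ\chi_1$ for quasiconformal maps $\chi_0,\chi_1$ that are conformal in $\Delta$ and isotopic relative to $\C\setminus W$. We may take $\chi_0$ of least dilatation in its isotopy class. Define $\chi_j$ in the same class by $\chi_{j-1}\circ f=f_2\circ\chi_j$. It has the same dilatation and is conformal in $f^{-j}(\Delta)$. A subsequential limit is extremal in the class and conformal in $\mathcal B$.

Suppose that the Beltrami coefficient $\mu$ of this limit is not zero. The Hamilton--Krushkal theorem \cite{GL00} gives holomorphic $q_n$ of norm one on $W$ with $\int\mu q_n\to\|\mu\|_\infty$. They satisfy \eqref{eq:sampling}, which is impossible. Hence $\chi_0$ and $\chi_1$ are affine. They agree on $\Delta$, so they are equal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{subsec:B}

Part (a) follows from Theorem \ref{thm:A} and the remark after Lemma \ref{lem:max}.

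For (b), take a small round disk $U$ with $g(c)\in\partial U$, and a component $U'$ of $g^{-1}(U)$ with $c\in\partial U'$. Then $U'$ is a quasi-disk and $g:\overline{U'}\to\overline U$ is a quasisymmetric homeomorphism. Let $\psi$ be the affine map with $\psi(\D)=U$ and $\psi(1)=g(c)$. Let $A$ consist of the points $\psi^{-1}(s_j)$ together with, for each $j$, a chain of $k_j-1$ new points. Assign to each point of $A$ its successor in the chain, the last successor being $w_j$.

The image under $\psi$ of each successor is a regular value of $g$, so it has infinitely many preimages. We can therefore extend $(g|_{\overline{U'}})^{-1}\circ\psi\circ R_\theta$ from $\CD$ to a quasiconformal map $\varphi$ of $\C$ such that $F=\psi^{-1}\circ g\circ\varphi$ maps each point of $A$ to its successor. Then $(F,A)$ is a premodel without periodic points in $A$, and (a) applies. \qed

\medskip
Apply the same construction to $g(z)=ze^z$, with $A=\{\psi^{-1}(0)\}$ and $\varphi(\psi^{-1}(0))=0$. The realization $f$ fixes its asymptotic value, which we place at $0$. It has one zero and one critical point, both simple, and it has finite order by the H\"older continuity of quasiconformal maps. So $f(z)=aze^z$ up to linear conjugacy. The center of $\Delta$ is a nonzero fixed point with multiplier $\lambda=e^{2\pi i\theta}$, which forces $a=e^{1-\lambda}$. This is \cite[Theorem A]{YZZ26}.

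For the same $g$, we may instead take for $U$ the disk with diameter $[-1/e,0]$, and for $U'$ its preimage with $-1,0\in\partial U'$. Take $A=\emptyset$, and let $\psi$ be a quasiconformal map with $\psi(\D)=U$, $\psi(1)=-1/e$ and $\psi(w)=0$, for any $w\in\T\setminus\{1\}$. The realization has a bounded Siegel quasi-disk whose boundary contains the asymptotic value at the prescribed position $w$.

\section{Escaping sequences in Teichm\"uller space}\label{sec:escape}

\subsection{The pullback map}

In this section a \emph{Thurston map} is a pair $(H,P)$ of the following kind. The map $H:\C^*\to\EC$ is $g\circ\varphi$, where $\varphi$ is quasiconformal and fixes $0,\infty$, and $g$ is meromorphic in $\C^*$ with essential singularities at $0$ and $\infty$. The finite set $P$ has at least four points and contains $0$, $\infty$, the singular values of $H$, and $H(P\cap\C^*)$. The iterate $H^k$ is a covering of infinite degree from $X_k=H^{-k}(\EC\setminus P)$ onto $\EC\setminus P$. The complement of $X_k$ is a countable compact set containing $P$.

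A Jordan curve in $\EC\setminus P$ is \emph{essential} if each side contains at least two points of $P$. A \emph{lift} of a curve is a closed component of its preimage. A lift of an inessential curve bounds a disk with at most one point outside $X_1$, so it is inessential. A curve has only finitely many essential lifts, since they all meet a fixed compact subset of $\C^*$.

A \emph{multicurve} $\Gamma$ is a family of disjoint, non-isotopic essential curves; it has at most $\#P-3$ members. Let $\lambda(\Gamma)$ be the spectral radius of the matrix
\[
M_{\gamma\delta}=\sum_{\delta'}\frac1{\deg(H:\delta'\to\delta)},\qquad\gamma,\delta\in\Gamma,
\]
where $\delta'$ runs over the lifts of $\delta$ isotopic to $\gamma$. A \emph{Levy cycle} of $(H,P)$ is a cyclically ordered multicurve in which each curve is isotopic to a lift of degree one of the preceding curve. It has $\lambda\geq1$.

Let $\MT$ be the Teichm\"uller space of $(\EC,P)$, with the metric $d=\frac12\log K$ and base point $o=[\id]$. The pullback map $\sigma:\MT\to\MT$ is defined by $\sigma[\phi]=[\phi']$, where $\phi\circ H\circ(\phi')^{-1}$ is holomorphic. Quasiconformal maps lift with the same dilatation, so $\sigma$ is $1$-Lipschitz. In fact
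\begin{equation}\label{eq:strict}
d(\sigma x,\sigma y)<d(x,y)\quad\text{for }x\neq y.
\end{equation}
Indeed, in case of equality the lift of the Teichm\"uller map is again a Teichm\"uller map. The pullback of its quadratic differential is then integrable, which is impossible in infinite degree.

For a measured foliation $\mathcal G$ and $x\in\MT$, there is a unique integrable holomorphic quadratic differential on $x$ with vertical foliation $\mathcal G$ \cite{HM79}. Its norm is the extremal length $\EL_x(\mathcal G)$. For a curve this is the reciprocal of the largest modulus of an annulus in its class. Extremal length is continuous in $(x,\mathcal G)$, and $\EL_x\leq e^{2d(x,y)}\EL_y$ \cite{Ker80}. With $i$ denoting the intersection number, the formula of Gardiner and Masur \cite{GM91} states that
\begin{equation}\label{eq:GM}
\EL_x(\mathcal G)=\sup_\beta\frac{i(\mathcal G,\beta)^2}{\EL_x(\beta)},
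\end{equation}
where $\beta$ runs over the essential curves.

\begin{prop}\label{prop:escape}
Let $\varepsilon\geq0$. Suppose that $x_n\in\MT$ satisfy $R_n:=d(o,x_n)\to\infty$, that $d(x_n,\sigma x_n)$ is bounded, and that
\[
\liminf_{n\to\infty}\big(d(o,\sigma^kx_n)-R_n\big)\geq-k\varepsilon\quad\text{for all }k\geq1.
\]
Then $(H,P)$ has a Levy cycle, or it has a multicurve $\Gamma$ with $\lambda(\Gamma)\geq e^{-2\varepsilon}$. In the second case $\Gamma$ consists of a multicurve $\Gamma_0$ and its iterated essential lifts. Moreover, $\Gamma_0$ has zero intersection number with every curve $\beta$ for which $\EL_{x_n}(\beta)$ is bounded.
\end{prop}

\begin{cor}\label{cor:fixed}
If $\lambda(\Gamma)<1$ for every multicurve $\Gamma$, then $\sigma$ has a unique fixed point.
\end{cor}

\begin{proof}
The numbers $a_j=d(o,\sigma^jo)$ have increments bounded by some $C$. Suppose that they are unbounded. Given $n$, take $j'$ with $a_{j'}>n+nC$, and let $j$ be the last index before $j'$ with $a_j\leq n$. Then $a_j\geq n-C$, and $a_{j+k}\geq a_j$ for $k\leq n$. The points $x_n=\sigma^jo$ satisfy the hypotheses of Proposition \ref{prop:escape} with $\varepsilon=0$, a contradiction.

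So the orbit of $o$ has an accumulation point $x$. Since $d(\sigma^jo,\sigma^{j+1}o)$ is non-increasing, $d(x,\sigma x)=d(\sigma x,\sigma^2x)$. Now use \eqref{eq:strict}.
\end{proof}

The rest of this section proves Proposition \ref{prop:escape}.

\subsection{A limiting ray and an invariant density}

Let $r_n$ be the geodesic from $o$ to $x_n$. Let $\MF_{n,k}$ be the vertical foliation of the geodesic from $o$ to $\sigma^kx_n$, normalized by $\EL_o(\MF_{n,k})=1$. Its extremal length at $\sigma^kx_n$ is $e^{-2d(o,\sigma^kx_n)}$. After passing to a subsequence, $r_n$ converges to a ray $r$, and $\MF_{n,k}\to\MF_k$ for every $k\geq0$.

Let $q$ be the quadratic differential of $r$ at $o$, of norm one, with natural coordinates $x+iy$. Its vertical foliation is $\MF=\MF_0$, with measure $|dx|$. Let $\MF^\perp$ be the horizontal one. The surface $r(t)$ has coordinates $z_t=e^tx+ie^{-t}y$ and differential $q_t=dz_t^2$.

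We have $d(\sigma^kr_n(t),\sigma^kx_n)\leq R_n-t$, and $d(\sigma^kx_n,x_n)$ is bounded for each $k$. Also $d(\sigma^kr(t),o)\leq t+d(\sigma^ko,o)$. In the limit we obtain, for all $t\geq0$,
\begin{gather}
\EL_{\sigma^kr(t)}(\MF_k)\leq e^{2k\varepsilon}e^{-2t},\label{eq:one}\\
\EL_{\sigma^kr(t)}(\MF)\leq C_ke^{-2t},\qquad \EL_{\sigma^kr(t)}(\MF^\perp)\leq C_ke^{2t}.\label{eq:two}
\end{gather}
By \eqref{eq:GM} at the points $x_n$,
\begin{equation}\label{eq:three}
i(\MF,\beta)=0\quad\text{if }\EL_{x_n}(\beta)\text{ is bounded}.
\end{equation}

Fix $k\geq(\#P)^2$, and pull back the coordinates $x,y,z_t$ to $X=X_k$ by $H^k$. Then $z_t$ defines the complex structure $\sigma^kr(t)$. The area form $dx\,dy$ is independent of $t$, and its total mass is infinite. Let $Q_t=u_t\,dz_t^2$ be the integrable holomorphic quadratic differential on $\sigma^kr(t)$ with vertical foliation $e^t\MF_k$, and put $\rho_t=|u_t|^{1/2}$. By \eqref{eq:one}, $\|\rho_t\|_2^2=\|Q_t\|\leq e^{2k\varepsilon}$. Moreover
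\begin{equation}\label{eq:adm}
\int_\beta\rho_t\,ds_t\geq i(\MF_k,\beta),\qquad\text{where }ds_t^2=dx^2+e^{-4t}dy^2,
\end{equation}
for every rectifiable representative $\beta\subset X$ of an essential curve.

Let $\Sigma$ consist of $P$ and the zeros of $q$. Its $s$-neighborhood in the flat metric of $q_t$ has area $O(s^2)$, uniformly in $t$. Let $X(t,s)\subset X$ be the preimage of the complement of this neighborhood. If $w\in L^1(X)$, then its push-forward is integrable, so
\begin{equation}\label{eq:tight}
\sup_t\int_{X\setminus X(t,s)}|w|\to0\quad\text{as }s\to0.
\end{equation}
For $z\in X(t,s)$ and $|\zeta|<s$, we write $z+\zeta$ for the translate of $z$ in the coordinate $z_t$. The sign ambiguity disappears on the orientation double cover. There the horizontal and vertical flows are defined almost everywhere and preserve area.

\begin{lem}\label{lem:density}
As $t\to\infty$, $\rho_t$ converges in $L^2(X)$ to a function $\rho\neq0$ that is invariant under the vertical flow. For each $s>0$,
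\begin{equation}\label{eq:const}
\int_{z\in X(t,s)}\int_{|\zeta|<s}\big|\rho_t^2(z+\zeta)-\rho^2(z)\big|\to0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal C_t$ be the convex set of non-negative Borel functions that satisfy \eqref{eq:adm} in place of $\rho_t$. If $w\in\mathcal C_t$, then $\EL_{\sigma^kr(t)}(\beta)\geq e^{2t}i(\MF_k,\beta)^2/\|w\|_2^2$ for all $\beta$; curves through the countable set $\EC\setminus X$ are negligible. By \eqref{eq:GM}, $\|w\|_2^2\geq\|Q_t\|$. So $\rho_t$ has least norm in $\mathcal C_t$. These sets decrease with $t$. For $t'\geq t$ the parallelogram law gives
\[
\|\rho_{t'}-\rho_t\|_2^2\leq2\big(\|\rho_{t'}\|_2^2-\|\rho_t\|_2^2\big).
\]
The norms are thus non-decreasing. They are bounded, so $\rho_t\to\rho\neq0$.

Cauchy's estimate for $u_t$, integrated over $X(t,s)$, gives for $|\zeta|\leq s/2$
\[
\int_{X(t,s)}|u_t(z+\zeta)-u_t(z)|\leq C|\zeta|s^{-1}\|Q_t\|.
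\]
A vertical displacement by $b$ in the coordinate $y$ corresponds to $\zeta=ibe^{-t}$. Letting $t\to\infty$ and then $s\to0$, and using \eqref{eq:tight}, we get the invariance of $\rho$.

By this invariance, $\rho(z+\zeta)$ is the value of $\rho$ at the horizontal translate of $z$ by $e^{-t}\operatorname{Re}\zeta$ in the coordinate $x$. So \eqref{eq:const} follows from $\rho_t^2\to\rho^2$ in $L^1$ and the continuity of the horizontal flow on $L^1$.
\end{proof}

Let $\mu$ be the push-forward of $\rho^2\,dx\,dy$ by $H^k$. It is finite and absolutely continuous. We distinguish whether or not $\mu$ is carried by the cylinders of closed vertical leaves of $q$.

\subsection{Mass outside the vertical cylinders}

\begin{lem}\label{lem:levy}
If $\mu$ is not carried by the vertical cylinders, then $(H,P)$ has a Levy cycle.
\end{lem}

\begin{proof}
\emph{Step 1: thick points.} Call a point \emph{$s$-thick at time $t$} if it is the center of an embedded flat disk of radius $s$ for $q_t$, disjoint from $\Sigma$. We find $s>0$ and $t_n\to\infty$ such that the $s$-thick points at time $t_n$ have $\mu$-mass bounded below.

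A point at distance more than $10s$ from $\Sigma$ that is not $s$-thick lies on a closed geodesic of length at most $2s$. This geodesic belongs to a maximal cylinder of height more than $2s$. Such cylinders cannot cross each other, so they are disjoint and there are fewer than $\#P$ of them.

Let $\mu'$ be the part of $\mu$ outside the vertical cylinders, of mass $3a>0$. By \eqref{eq:tight}, choose $s_1<1/2$ such that the $10s_1$-neighborhood of $\Sigma$ always has $\mu$-mass at most $a$. At any given time, either the $s_1$-thick points have mass at least $a$, or one of the cylinders above, say $\mathcal A$, has $\mu'(\mathcal A)\geq a/\#P$. In the second case $\mathcal A$ is not vertical, and its area is bounded below by absolute continuity. At some later time its circumference equals $1$, and then its height is bounded below. For a small constant $s$, all points of $\mathcal A$ at distance more than $10s$ from $\Sigma$ are then $s$-thick, and they carry half of its mass. This proves the claim.

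The part of $X$ where $\rho$ is very small or very large carries little of the measure $\rho^2\,dx\,dy$. So by \eqref{eq:const} we can choose points $z_n\in X$ over $s$-thick points such that $|u_{t_n}(z_n+\zeta)|$ tends to a positive constant in $L^1(\{|\zeta|<s\})$. Along a subsequence, the holomorphic functions $u_{t_n}(z_n+\zeta)$ tend to a constant $\kappa\neq0$.

\medskip
\emph{Step 2: a rational limit.} Identify $\sigma^kr(t_n)$ and $r(t_n)$ with $\EC$ so that the flat charts at $z_n$ and $H^k(z_n)$ have the form $\zeta\mapsto\zeta+O(\zeta^3)$. Pass to a subsequence along which these univalent charts converge. We may also assume that the marked points converge, to finite sets $P_*'$ and $P_*$ respectively, and that $Q_{t_n}\to Q_*$ and $q_{t_n}\to q_*$ away from these sets. Both limits are integrable and nonzero.

Let $g_n$ be the holomorphic map representing $H^k$, and $\tau_n$ its inverse branch fixing $0$. Then $\tau_n\to\tau$ near $0$, and $\tau^*Q_*=\kappa q_*$. For large $n$, the branch $\tau_n$ continues along any given path in $\EC\setminus P_*$, univalently on each disk of a chain. By Koebe's theorem the continuations converge to a continuation of $\tau$, for which $\tau^*Q_*=\kappa q_*$ still holds.

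Distinct branches of $g_n^{-1}$ map a small disk about $0$ onto disjoint sets, and so do their limits. The limit images all have the same positive $|Q_*|$-area. Hence there are fewer than $N$ of them, for some $N$. Fix generators of $\pi_1(\EC\setminus P_*)$. If the monodromy orbit of $\tau_n$ had $N$ or more elements, then $N$ of them would be reached by words of length at most $N$. This can happen only for finitely many $n$. So, along a subsequence, the monodromy is a fixed finite permutation action.

Thus $\tau$ is single-valued and injective on a finite covering of $\EC\setminus P_*$. It extends to an isomorphism from the compactified covering onto $\EC$. Its inverse defines a rational map $g_*$ with
\[
g_n\to g_*\ \text{ locally uniformly off }g_*^{-1}(P_*),\qquad P_*'\subset g_*^{-1}(P_*),\qquad Q_*=\kappa\,g_*^*q_*.
\]

\emph{Step 3: a chain of curves.} Let $b\in P_*'$ be the limit of the marked point corresponding to the essential singularity $\infty$, and put $b_0=g_*(b)$. Since $q_*$ has at most simple poles,
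\[
\deg_bg_*\leq\deg_bg_*\cdot(\operatorname{ord}_{b_0}q_*+2)=\operatorname{ord}_bQ_*+2\leq\#P.
\]
Let $\gamma_0$ be a small circle about $b_0$. For large $n$ it has a lift $\gamma_k$ under $g_n$ that surrounds $b$ and has degree $\deg_bg_*$. Put $\gamma_j=H^{k-j}(\gamma_k)$, regarded as curves in $\EC\setminus P$ depending on $n$.

One side of $\gamma_k$ contains an essential singularity, hence infinitely many points of $H^{-1}(P)$. The other side contains at least three points of $P$, because $Q_*$ has at least four poles. So $\gamma_k$ is not a lift of an inessential curve. Therefore $\gamma_0,\dots,\gamma_{k-1}$ are essential.

The curve $\gamma_0$ is the core of annuli in $r(t_n)$ whose moduli tend to infinity. They lift with bounded degree, so $\EL_{\sigma^jr(t_n)}(\gamma_j)\to0$ for $j<k$. A flat geodesic minimizes both transverse measures. Hence the $q_{t_n}$-length of the class of $\gamma_j$ is at most
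\[
e^{t_n}i(\MF,\gamma_j)+e^{-t_n}i(\MF^\perp,\gamma_j),
\]
which tends to $0$ by \eqref{eq:GM} and \eqref{eq:two}. On the other hand, a curve that intersects $\gamma_0$ essentially must cross a fixed annulus around $\gamma_0$. Its $q_{t_n}$-length is bounded below, since $q_{t_n}\to q_*\neq0$. So $i(\gamma_j,\gamma_0)=0$ for large $n$. Lifts of disjoint curves are disjoint, and therefore $\gamma_0,\dots,\gamma_{k-1}$ have pairwise zero intersection numbers.

The product of the degrees of the maps $\gamma_j\to\gamma_{j-1}$ is at most $\#P$. As $k\geq(\#P)^2$, there are $\#P$ consecutive curves joined by maps of degree one. Two of them are isotopic, and this gives a Levy cycle.
\end{proof}

\subsection{Mass in the vertical cylinders}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Suppose that there is no Levy cycle. By Lemma \ref{lem:levy}, for every large $k$ the measure $\mu$ is carried by the vertical cylinders of $q$. Let $\Gamma_0$ be the multicurve of their cores. The last assertion of the proposition follows from \eqref{eq:three}.

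Let $\gamma$ be an essential lift under $H^j$ of a curve of $\Gamma_0$. Then $\EL_{\sigma^jr(t)}(\gamma)=O(e^{-2t})$. By \eqref{eq:GM} and \eqref{eq:two}, $i(\MF,\gamma)=0$, so $\gamma$ does not cross $\Gamma_0$. Lifting this relation, we see that $\Gamma_0$ and all its iterated essential lifts form a multicurve $\Gamma$. Let $M$ be its matrix. Let $\mathbf m$ be the vector of moduli of the vertical cylinders at time $0$, extended by zero to $\Gamma$.

Fix a large $k$. A component of the preimage of a vertical cylinder under $H^k$ is an infinite strip or an annulus. On a strip, the invariant $L^2$ function $\rho$ vanishes. On an annulus $\mathcal A$, the function $u_t$ is periodic and holomorphic with bounded $L^1$ norm, and the modulus of $\mathcal A$ tends to infinity with $t$. The Fourier expansion of $u_t$ shows that $\rho$ is constant on $\mathcal A$.

If $\mathcal A$ is inessential, this constant is zero. Indeed, $\mathcal A$ together with one of its sides is then a disk in which $Q_t$ has at most one pole. Uniformize this disk by $\D$, with the possible pole at $0$. The pole is simple, so the mass of $Q_t$ in $\{|w|<s\}$ is at most $s\|Q_t\|$. A compact subset of $\mathcal A$ lies in such a disk, with $s\to0$ as $t\to\infty$.

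So $\rho$ is carried by finitely many essential annuli $\mathcal A_j$, with cores $\gamma_j\in\Gamma$ and moduli $m_j$ at time $0$. Let $w_j$ be the integral of $\rho\,|dx|$ across $\mathcal A_j$. Then
\begin{equation}\label{eq:weights}
\sum_j\frac{w_j^2}{m_j}=\|\rho\|_2^2\leq e^{2k\varepsilon},\qquad\sum_jm_j\leq\|M^k\mathbf m\|_1.
\end{equation}

We claim that $i(\MF_k,\beta)\leq\sum_jw_j\,i(\gamma_j,\beta)$ for every essential curve $\beta$. Take a representative in $X$ that crosses the middle third of each $\mathcal A_j$ horizontally, exactly $i(\gamma_j,\beta)$ times. Apply horizontal homeomorphisms of the $\mathcal A_j$ that squeeze their outer thirds. For any $\eta>0$, we obtain a representative with
\[
\int\rho\,|dx|<\sum_jw_j\,i(\gamma_j,\beta)+\eta.
\]
We may take it polygonal and disjoint from the singularities. The same inequality then holds for a thin band of parallel curves. Average \eqref{eq:adm} over this band and let $t\to\infty$. Since $\rho_t\to\rho$ in $L^2$ and $ds_t\to|dx|$, the claim follows.

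By the claim, \eqref{eq:GM}, \eqref{eq:weights} and the Cauchy--Schwarz inequality,
\[
1=\EL_o(\MF_k)\leq\Big(\sum_jw_j\EL_o(\gamma_j)^{1/2}\Big)^2\leq e^{2k\varepsilon}\,\|M^k\mathbf m\|_1\max_{\gamma\in\Gamma}\EL_o(\gamma).
\]
This holds for all large $k$. Hence $\lambda(\Gamma)\geq e^{-2\varepsilon}$.
\end{proof}

\section{The holomorphic model}\label{sec:model}

We return to the notation of \S\ref{subsec:models}. In this section $\theta$ is any irrational number, and $(F,A)$ has no Levy cycle.

\subsection{The reduction to rational rotation numbers}

Choose reduced fractions $\theta_n=p_n/q_n\to\theta$, and put $O_n=v_0+\frac1{q_n}\Z$. For $v\in V$, let $\alpha_n(v)$ be a nearest point of $O_n$, chosen compatibly with translation by $1$. For large $n$ the map $\alpha_n$ is strictly increasing. Choose smooth maps $\xi_n,\xi_n'\in\MS$, close to the identity and supported in a collar disjoint from $B$, such that $\xi_n=\alpha_n$ on $V$ and
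\[
F_n=\xi_n\circ\HF\circ(\xi_n')^{-1}
\]
has the lift $x\mapsto x+\theta_n$ on the circle. Then $F_n$ is a model with data $(\theta_n,\alpha_n)$. With $P_n=B\cup O_n$, it is a Thurston map in the sense of \S\ref{sec:escape}.

The next lemma adapts the argument of Berstein and Levy for polynomials. Put $N=\#B$.

\begin{lem}\label{lem:gap}
If a multicurve $\Gamma$ of $(F_n,P_n)$ is disjoint from $\T$, then $\lambda(\Gamma)\leq2^{-1/N}$.
\end{lem}

\begin{proof}
On isotopy classes of curves disjoint from $\T$, the maps $F_n$ and $\HF$ have the same lifts, so we work with $\HF$. We may assume that the matrix $M$ of $\Gamma$ is irreducible. Call a curve \emph{outer} if it lies outside $\CD$. Outer lifts are lifts under $\omega\circ F$, so Lemma \ref{lem:max} applies to them.

First we show that $\Gamma$ lies on one side of $\T$. If an outer lift of $\delta$ surrounds $\T$ or a point of $A_1$, then $\delta^{\Int}$ meets $\T$. So $\delta$ is outer and surrounds $\T$. Now suppose that an essential outer curve $\gamma$ is a lift of a curve $\delta\subset\D$. Then $\gamma^{\Int}$ contains a point of $A$, and so $\delta^{\Int}$ contains a point of $\iota(A_1)$. Hence the outer curve $\iota(\delta)$ surrounds $\T$ or a point of $A_1$. By the first observation and symmetry, every curve having an iterated lift isotopic to $\delta$ lies in $\D$. So $\gamma$ and $\delta$ cannot both belong to an irreducible $\Gamma$.

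By symmetry we may assume that $\Gamma$ consists of outer curves; there are fewer than $N$ of them. Isotopic essential curves have intersecting interiors. So by Lemma \ref{lem:max}, each entry of $M^k$ is either zero or the reciprocal of the degree of a single chain of $k$ lifts in $\Gamma$.

There is no cycle of lifts of degree one in $\Gamma$. Its interiors would be mapped homeomorphically, so they would not contain $\T$, which carries a critical point. The marked points in them would be periodic, hence in $A$. This would be a Levy cycle of $(F,A)$. Therefore, among any $N$ consecutive lifts in a chain, one has degree at least two. The entries of $M^k$ are thus at most $2^{-\lfloor k/N\rfloor}$.
\end{proof}

The counting in the next proof is that of Pilgrim and Tan \cite{PT98}.

\begin{lem}\label{lem:unobstructed}
For large $n$, every multicurve of $(F_n,P_n)$ has $\lambda(\Gamma)<1$.
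\end{lem}

\begin{proof}
Suppose that $\Gamma$ is irreducible with $\lambda(\Gamma)\geq1$. Let $w(\gamma)$ be the least number of points in which a curve isotopic to $\gamma$ meets $\T$. By Lemma \ref{lem:gap}, $w\not\equiv0$ on $\Gamma$. Since $F_n|_\T$ is a homeomorphism,
\[
\sum_\gamma M_{\gamma\delta}\,w(\gamma)\leq\sum_{\delta'}w(\delta')\leq w(\delta),
\]
where $\delta'$ runs over the lifts of $\delta$ isotopic to curves of $\Gamma$. Pairing with a positive eigenvector of $M$ shows that equality holds for every $\delta$. So all these lifts with $w>0$ have degree one.

Every curve of $\Gamma$ is isotopic to a lift of a curve of $\Gamma$ whose value of $w$ is at least as large. Hence there is a cycle on which $w$ is maximal. We obtain curves $\delta_0,\delta_1,\dots$, each isotopic to a curve of $\Gamma$ and in minimal position with $\T$, such that $\delta_{j+1}$ is a lift of $\delta_j$ of degree one. Counting intersections shows that $\delta_{j+1}$ meets $F_n^{-1}(\T)$ only in $\T$. So an outer arc $e_0$ of $\delta_0\setminus\T$ lifts successively to outer arcs $e_j\subset\delta_j$ with both endpoints on $\T$. These arcs can be made pairwise disjoint by isotopies preserving $\T$ and $P_n$.

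The endpoints of $e_0$ lie in two gaps of $\T\setminus O_n$, and those of $e_j$ lie in the same gaps rotated by $-j\theta_n$. Every rotation by a multiple of $1/q_n$ occurs. The two gaps must then be equal or adjacent, since otherwise the rotation by $1/q_n$ would give linked endpoints. So $e_j$ cuts off from $\EC\setminus\CD$ a half-disk $U_j$ whose base contains at most one point of $O_n$. Half-disks with distant bases contain different points of $B$. If $q_n$ is large compared with $N$, some $U_j$ therefore contains no point of $B$.

By minimal position, the base of this $U_j$ contains exactly one point $y\in O_n$. The union of $U_j$, its base and $\iota(U_j)$ is a disk with $y$ as its only marked point. Pull it back along $\T$. If $(F_n|_\T)^{-1}(y)$ were critical, the lift of $e_j$ that starts on $\T$ would not end on $\T$. So the pullback has degree one, and $U_{j+1}$ again contains no point of $B$. Repeating, we find that $O_n$ contains no critical point. This contradicts the choice of $v_0$.
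\end{proof}

By Corollary \ref{cor:fixed}, the pullback map of $(F_n,P_n)$ has a unique fixed point. It is invariant under the symmetry induced by $\iota$. By uniqueness of Teichm\"uller maps, it is represented by a quasiconformal map $\psi_n\in\MS$ fixing $v_0$. Thus
\[
G_n=\psi_n\circ F_n\circ(\psi_n')^{-1}
\]
is holomorphic for some $\psi_n'\in\MS$ isotopic to $\psi_n$ relative to $P_n$. Both maps preserve $\T$, so the isotopy can be chosen in $\MS$.

Hence $G_n$ is a holomorphic model with data $(\theta_n,\alpha_n)$. Its associated maps are $\phi_n=\psi_n\circ\xi_n$, $\phi_n'=\psi_n'\circ\xi_n'$ and $h_n=\psi_n|_\T$, with the lift normalized by $h_n(v_0)=v_0$. We write $B_n=B_{G_n}$ and $V_n=V_{G_n}$.

\subsection{The bounds near the circle}

The \emph{combinatorial length} of an arc $I\subset\T$ is the length of $h_n^{-1}(I)$ in $\R/\Z$. It is preserved by $G_n$ when the endpoints of $I$ lie in $h_n(O_n)$. The combinatorial distances between the points of $V_n$ are bounded below. For $y\in\T$ put
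\[
r_n(y)=\dist(y,B_n)\leq1,\qquad d\nu_n=\frac{|dy|}{r_n(y)}.
\]
We will use the following standard estimate. If an annulus of modulus at least $m$ separates an arc $I\subset\T$ from a point $z$ and from $\infty$, then $\dist(z,I)\geq c(m)|I|$.

\begin{lem}\label{lem:no-pinch}
Along a subsequence, there are arcs $T_n\subset\T$ with $\nu_n(T_n)\leq1$ whose combinatorial lengths are bounded below.
\end{lem}

\begin{proof}
Suppose not. Then $L_n:=\nu_n(\T)\to\infty$. For large $n$, every round disk orthogonal to $\T$ that contains $y\in\T$ and has radius $r_n(y)/10$ is a good disk. We now drop the index $n$ from $G$, $r$, $\nu$ and $L$. By Lemma \ref{lem:good} and the estimate above,
\begin{equation}\label{eq:nu}
\nu\big((G|_\T)^{-1}(I)\big)\leq C\,(\nu(I)+1)\quad\text{for every arc }I\subset\T.
\end{equation}

\emph{Step 1: deep points.} Fix $k\geq0$, and put $B^k=B_n\cup\bigcup_{0\leq j<k}G^j(V_n)$. The map $G^k$ is a covering over $\EC\setminus B^k$, and the preimage of this set avoids $B_n$. For $y\in\T$, let $a(y)$ be a nearest point of $B_n$. Call $y$ \emph{$(\varepsilon,k)$-deep} if $r(y)<\varepsilon$ and no $p\in B^k$ satisfies
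\[
\varepsilon\, r(y)\leq|p-a(y)|\leq r(y)/\varepsilon .
\]
Use the coordinate $Z_y=(z-a(y))/(y-a(y))$. As $\varepsilon\to0$, the set $B^k$ tends to $\{0,\infty\}$ in this coordinate. The point $\iota(a(y))$ tends to $0$, so $\T$ tends to $\R$ and $\nu$ tends to $|dZ_y/Z_y|$.

The points that are not deep form a number of arcs bounded in terms of $N$, $\#V$ and $k$. Their $\nu$-measure is bounded independently of $n$: each pair $(a,p)$ contributes $O(\log(1/\varepsilon))$, and the set $\{r\geq\varepsilon\}$ contributes at most $2\pi/\varepsilon$. By \eqref{eq:nu}, their preimage under $G^k|_\T$ also has bounded measure.

\medskip
\emph{Step 2: a gap for the derivative.} Let $J(x)=|(G^k)'(x)|\,r(x)/r(G^k(x))$ be the derivative of $G^k|_\T$ with respect to $\nu$. We claim that for each $\eta>0$ there is $\varepsilon>0$ with the following property. If $x$ and $y=G^k(x)$ are $(\varepsilon,k)$-deep, then either $J(x)\geq3/2$, or
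\begin{equation}\label{eq:isom}
|J(x)-1|<\eta\quad\text{and}\quad|Z_y\circ G^k-Z_x^{\pm1}|<\eta\ \text{ on }\{\tfrac12\leq|Z_x|\leq2\}.
\end{equation}
To see this, take a sequence of such pairs with $\varepsilon\to0$ and $J(x)<3/2$. In the coordinates $Z_y$ and $Z_x$, let $\tau$ be the branch of $G^{-k}$ with $\tau(1)=1$. It continues along all paths in annuli that exhaust $\C^*$. It omits $0$ and $\infty$, and $|\tau'(1)|>2/3$. By Koebe's theorem, a subsequence of the functions $\tau(e^w)$ converges to an entire function $E$ that omits $0$ and has $|E'(0)|\geq2/3$.

If the degrees with which these annuli lift were infinite or unbounded, then $E$ would be injective, which is impossible. So along a subsequence they equal some $d$. Then $E$ has period $2\pi id$ and is injective on the quotient cylinder. Hence $E(w)=e^{\pm w/d}$. The derivative bound forces $d=1$, and the claim follows.

Since $G^k|_\T$ is a homeomorphism, $\int J\,d\nu=L$. By the claim and Step 1, $\int(1-J)^+d\nu\leq\eta L+O(1)$ for each $\eta>0$. Therefore
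\[
\int|J-1|\,d\nu=o(L).
\]
In particular, for each $\eta$, \eqref{eq:isom} holds outside a set of measure $o(L)$. Let $\Lambda:\T\to\R/\Z$ be a coordinate given by the measure $\nu/L$. In this coordinate $G^k$ is uniformly close to a rotation. Its rotation number is $k\theta_n$, so
\begin{equation}\label{eq:rot}
\Lambda\circ G^k=\Lambda+k\theta+o(1)\quad\text{uniformly on }\T.
\end{equation}

\emph{Step 3: a reflection.} Let $\varepsilon_n\to0$ so slowly that the points that are not $(\varepsilon_n,0)$-deep have measure $o(L)$. The remaining points form boundedly many arcs on which $a(y)$ is constant. One of these arcs, $I$, has $\nu(I)\geq cL$, where $c\in(0,1)$ depends only on $N$. Let $\pi:\T\to\T$ be the reflection in the line through $0$ and this constant point $a(y)$. For $y\in I$ we have $Z_y(\pi(y))=-1+o(1)$ and $r(\pi(y))=(1+o(1))\,r(y)$. So, for some constants $b_n$,
\begin{equation}\label{eq:refl}
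\Lambda\circ\pi=b_n-\Lambda+o(1)\quad\text{on }I.
\end{equation}

Choose $k$ with $k\theta\in(0,c/3)$ modulo $1$. By \eqref{eq:rot}, for large $n$ there is $x\in I$ with $G^k(x)\in I$ at which \eqref{eq:isom} holds with a small fixed $\eta$. Both maps $Z\mapsto Z^{\pm1}$ fix $-1$. So $G^k(\pi(x))$ and $\pi(G^k(x))$ are at bounded $\nu$-distance. By \eqref{eq:rot} and \eqref{eq:refl}, however, their $\Lambda$-coordinates differ by $2k\theta+o(1)$. As $2k\theta\notin\Z$, this is a contradiction.
\end{proof}

\begin{prop}\label{prop:collar}
Along a subsequence, the following hold.
\begin{enumerate}
\item[(a)] There is a collar $\mathcal N$ that avoids all the sets $B_n$ and contains no critical point of $G_n$ off $\T$.
\item[(b)] The maps $G_n$ converge uniformly on $\mathcal N$ to a holomorphic map $G_\infty$.
\item[(c)] The maps $h_n$ converge to a homeomorphism $h$, and $G_\infty(h(x))=h(x+\theta)$.
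\end{enumerate}
\end{prop}

\begin{proof}
Subdividing the arcs of Lemma \ref{lem:no-pinch}, we may assume that $\nu_n(T_n)\leq1/100$. Fix any small $\ell>0$ and let $n$ be large. Divide $\T$ into arcs with endpoints in $h_n(O_n)$ and combinatorial lengths between $\ell$ and $2\ell$. Start from one of them contained in $T_n$. As long as the current arc has a neighbor of less than half its Euclidean length, move to that neighbor. This process stops, within distance $|T_n|$ of $T_n$, at an arc $I_0$ whose two neighbors have length at least $|I_0|/2$.

There is thus a round disk $D_0\supset I_0$ orthogonal to $\T$ that avoids $B_n$, meets $\T$ within $I_0$ and its two neighbors, and has $\Mod(D_0\setminus I_0)$ bounded below. Let $D_k\supset I_k$ be the successive pullbacks. The arc $D_k\cap\T$ has combinatorial length at most $6\ell$, so every $D_k$ is a good disk. By Lemma \ref{lem:good}, $\Mod(D_k\setminus I_k)\geq c\,d_*^{-k}$.

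Since $\theta$ is irrational, there is $K=K(\ell)$ such that, for large $n$, every arc $J$ of combinatorial length at most $\ell/2$ lies in some $I_k$ with $1\leq k\leq K$. Therefore
\begin{equation}\label{eq:space}
\dist(J,\partial D_k)\geq c(\ell)\,|J|.
\end{equation}

Divide $\T$ into at most $4/\ell$ pieces of combinatorial length between $\ell/4$ and $\ell/2$. One of them has Euclidean length at least $\ell$. By \eqref{eq:space}, for each piece $J$, one of the next $25$ pieces has length at least $c(\ell)|J|/25$. Going once around the circle, we find that every arc of combinatorial length at least $15\ell$ has Euclidean length at least $c'(\ell)>0$. Since $\ell$ is arbitrary, the maps $h_n^{-1}$ are equicontinuous.

Now fix $\ell$. The arcs $J$ of combinatorial length $\ell/2$ have Euclidean length bounded below. By \eqref{eq:space}, each point of $\T$ has a neighborhood of definite size contained in some $D_k$ with $k\geq1$. With Lemma \ref{lem:good}, this gives (a). On $D_k$ the map $G_n$ omits $0$, $\infty$ and a point of $\T$, so Montel's theorem gives (b).

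The limit $G_\infty|_\T$ is analytic, monotone and of degree one, so it is a homeomorphism. Along a subsequence, $h_n^{-1}$ converges to a monotone semiconjugacy from $G_\infty$ to the rotation by $\theta$. By Yoccoz's theorem this semiconjugacy is a homeomorphism, which gives (c).
\end{proof}

\subsection{The bound in Teichm\"uller space}

We restrict to the subsequence of Proposition \ref{prop:collar}.

\begin{prop}\label{prop:bounded}
The classes $[\phi_n]$ have a bounded subsequence in the Teichm\"uller space of $(\EC,B\cup V)$.
\end{prop}

\begin{proof}
Suppose that they tend to infinity. Fix $\varepsilon>0$ with $e^{-2\varepsilon}>2^{-1/N}$. Let $m$ be large and $n\geq m$.

By Proposition \ref{prop:collar}(c), the sets $V_n$ and $V_m$ are close to $h(V)$. Choose $\xi\in\MS$, supported in $\mathcal N$ and $C^1$-close to the identity, that maps $V_n$ to $V_m$ and is a rotation on a fixed neighborhood of each point of $h(V)$. Near $\T$, the maps $\xi\circ G_n$ and $G_m$ are both $C^1$-close to $G_\infty$. They are holomorphic near their critical points, with the same critical values and local degrees. So on a fixed collar the equation
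\[
G_m\circ\eta=\xi\circ G_n
\]
has a symmetric solution $\eta$ that is $C^1$-close to the identity. It is found by taking roots near the critical points and by inverting $G_m$ elsewhere. Cut it off to a map $\eta\in\MS$ supported in $\mathcal N$. We fix $m$ so large that Lemma \ref{lem:unobstructed} applies to $F_m$, and that $\xi$ and $\eta$ have dilatation at most $e^\varepsilon$ for all $n\geq m$.

The map $G_n^\flat=\xi\circ G_n\circ\eta^{-1}$ is a model, with associated maps $\xi\circ\phi_n$ and $\eta\circ\phi_n'$. It equals $G_m$ on the circle, with the same lift, and its marked points there are $V_m$. So it has data $(\theta_m,\alpha_m)$, through the map $h_m$. Lemma \ref{lem:equiv} gives quasiconformal maps with
\[
\chi_n\circ F_m=G_n^\flat\circ\chi_n',\qquad\chi_n|_\T=h_m,
\]
where $\chi_n$ and $\chi_n'$ are isotopic relative to $P_m$.

Let $x_n=[\chi_n]=[\chi_n']$ in the Teichm\"uller space of $(\EC,P_m)$, and let $\sigma$ be the pullback map of $F_m$. Since $G_n$ is holomorphic, $\sigma[\xi^{-1}\circ\chi_n]=[\eta^{-1}\circ\chi_n']$. Therefore
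\[
d(x_n,\sigma x_n)\leq\varepsilon.
\]
Relative to $B\cup\xi_m(V)\subset P_m$, the map $\chi_n$ is isotopic to $\xi\circ\phi_n\circ\xi_m^{-1}$. Forgetting marked points does not increase distances, so $x_n\to\infty$. Thus Proposition \ref{prop:escape} applies. By Lemma \ref{lem:unobstructed}, $F_m$ has no Levy cycle. So we obtain multicurves $\Gamma_0\subset\Gamma$ with $\lambda(\Gamma)\geq e^{-2\varepsilon}$.

Let $\beta_j$ be the boundary of a thin neighborhood of the $j$-th closed gap of $\T\setminus O_m$. On the surface $x_n$, the collar $\mathcal N$ contains only the marked points $h_m(O_m)$, which do not depend on $n$. So $\EL_{x_n}(\beta_j)$ is bounded, and $\Gamma_0$ has zero intersection number with every $\beta_j$. No curve of $\Gamma_0$ is isotopic to a $\beta_j$, since $\beta_j$ crosses $\beta_{j+1}$. Hence $\Gamma_0$ can be isotoped off $\T$. As $F_m(\T)=\T$, its iterated lifts also avoid $\T$. Lemma \ref{lem:gap} now gives $\lambda(\Gamma)\leq2^{-1/N}<e^{-2\varepsilon}$, a contradiction.
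\end{proof}

\subsection{Proof of the Main Lemma}

Pass to the bounded subsequence of Proposition \ref{prop:bounded}. Replace $\phi_n$ by the Teichm\"uller map in its isotopy class relative to $B\cup V$. This map belongs to $\MS$, and the isotopy can be taken in $\MS$. Change $\phi_n'$ by the lifted isotopy. This affects neither $G_n$, nor its lift on the circle, nor the values of $\phi_n$ on $V$.

Now the maps $\phi_n$ are uniformly quasiconformal. So are the $\phi_n'$, because
\[
\phi_n\circ\HF=G_n\circ\phi_n'.
\]
All these maps fix $0$ and $\infty$ and preserve $\T$. Along a subsequence they converge uniformly to quasiconformal maps $\phi,\phi'\in\MS$. The map
\[
G=\phi\circ\HF\circ(\phi')^{-1}=\lim_{n\to\infty}G_n
\]
is holomorphic and agrees with $G_\infty$ near $\T$.

The homeomorphisms $(\phi_n')^{-1}\circ\phi_n$ fix $B$ and converge uniformly to $(\phi')^{-1}\circ\phi$. For large $n$ they are joined to their limit by an isotopy in $\MS$, relative to $B$, that moves the points of $\T$ only slightly. Hence $G$ is a model, and its lift on the circle is the limit of the lifts of the $G_n$. By Proposition \ref{prop:collar}(c),
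\[
G(h(x))=h(x+\theta)\ \text{ for }x\in\R,\qquad\phi(v)=\lim_{n\to\infty}h_n(\alpha_n(v))=h(v)\ \text{ for }v\in V.
\]
So $G$ has data $(\theta,\id)$. This proves the Main Lemma, and with it Theorems \ref{thm:A} and \ref{thm:B}. \qed

\end{document}
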